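\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\wt}{\operatorname{wt}}
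\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Regular isomorphism of Markov chains is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Regular isomorphism, that is, isomorphism with bounded anticipation in both
directions, is a classical coding relation between Markov chains. It has been
classified for Bernoulli shifts and for measures of maximal entropy, but not in
general. We prove that no effective classification exists: no algorithm decides
whether two mixing Markov chains with rational transition probabilities are
regularly isomorphic. The same holds for powers of the chains, and for chains
known to be finitarily isomorphic with exponentially decaying coding lengths.
The proof substitutes patches of equal weight for one another. An
order-theoretic property called \emph{negligibility} determines exactly when
these substitutions can be kept to finitely many patterns.
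\end{abstract}
\maketitle

\section{Introduction}

\subsection{\emph{Motivation}}

Entropy classifies mixing Markov chains up to isomorphism, and by Keane and
Smorodinsky \cite{KS} the isomorphism can be taken finitary. Such a code may
have to look arbitrarily far ahead before it writes a symbol. One may therefore
ask which chains can be coded into each other when the look-ahead is bounded
and the memory is not. Codes of this kind were introduced by Fellgett and Parry
\cite{FP}, and are among the subjects of the book of Parry and Tuncel \cite{PT}.

We recall the definitions. A \emph{Markov chain} $X$ is given by a finite
strongly connected directed graph with a positive transition probability on
each edge. It is the space of bi-infinite paths, with the shift $\sigma$ and
the stationary measure. Taking the edges as states gives the usual description
by a stochastic matrix. Two chains are \emph{regularly isomorphic}, written
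$X\sim Y$, if there are an isomorphism of measure spaces $\phi:X\to Y$ commuting
with $\sigma$ and an integer $N$ such that, almost everywhere,
\begin{equation}\label{eq:regular}
\begin{aligned}
 &(\phi x)_{(-\infty,0]}\text{ is a measurable function of }x_{(-\infty,N]},\\
 &(\phi^{-1}y)_{(-\infty,0]}\text{ is a measurable function of }y_{(-\infty,N]}.
\end{aligned}
\end{equation}
We write $X\sim_m Y$ if $\phi$ is only required to commute with $\sigma^m$.

Much is known about this relation. Tuncel \cite{Tu} showed that it preserves the
$\beta$-function, which settles the Bernoulli case. Boyle and Tuncel \cite{BT}
proved that two chains are regularly isomorphic if and only if they have a
common extension by right closing block codes of degree one, and they found an
ideal class invariant. For measures of maximal entropy, their theorem and the
work of Boyle, Marcus and Trow \cite{BMT} reduce the classification to entropy
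and an ideal class. Marcus and Tuncel \cite{MT} studied right closing codes onto
Bernoulli shifts. The case $N=0$, which amounts to isomorphism of one-sided
chains, was classified by Ashley, Marcus and Tuncel \cite{AMT}. To our knowledge
the general problem has remained open.

\begin{problem}\label{prob}
Classify mixing Markov chains up to regular isomorphism. In particular, is there
an algorithm that decides whether two chains with rational transition
probabilities are regularly isomorphic?
\end{problem}

We show that there is no such algorithm. The method comes from fractal geometry.
The futures of a fixed past form a Cantor set, and a regular isomorphism acts on
these sets locally as a bi-Lipschitz map. Ruan, Wang and Xi \cite{RWX} construct
bi-Lipschitz maps between self-similar sets by trading a misplaced patch for a
patch of the same size found deeper in the set. The trade reproduces the
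mismatch at a smaller scale. Since only finitely many mismatches occur, the two
sets acquire a common graph-directed decomposition, as in \cite{RRX}. We use the
same device. In our setting many trades are available at every step, and the
whole question is whether they can be chosen so that only finitely many
mismatches ever occur.

Several other ingredients have precedents. The maximum principle of Section~2
is modelled on the measure-preserving property of bi-Lipschitz maps
\cite{CP,FM}. Coding by a bijection between return loops is standard
\cite{Go,BBG}. Keeping counters bounded by responding to their signs is familiar
from energy games \cite{JLS}. Positivity in modules over polynomial rings was
studied in \cite{EMT}, and Lohrey and Steinberg \cite{LS} used tilings to prove
that a different problem about such modules is undecidable.

\subsection{\emph{Notations and Examples}}

Let $\bN=\{0,1,2,\dots\}$. For variables $\rho=(\rho_1,\dots,\rho_n)$ with
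$n\ge2$, put
\[
 P=\rho_1+\dots+\rho_n,\qquad \delta=1-P,\qquad R=\bZ[\rho]/(\delta).
\]
For a word $\bi=i_1\cdots i_L$ we write $\rho_\bi=\rho_{i_1}\cdots\rho_{i_L}$.
The ring $R$ is a polynomial ring over $\bZ$, in which the $\rho_i$ are pairwise
non-associate primes. A homogeneous polynomial that vanishes in $R$ is zero.

An \emph{ordering} of an $R$-module $M$ is a subset $\sO\subset M$ such that
\[
 \sO+\sO\subset\sO,\qquad \rho_i\sO\subset\sO\quad(1\le i\le n),\qquad
 \sO\cup(-\sO)=M.
\]
We write $k\ge k'$ if $k-k'\in\sO$, and $k>k'$ if $k'\ge k$ fails. Thus
$\rho_ik>\rho_ik'$ implies $k>k'$. The central notion of the paper is the
following: an element of $M$ is \emph{negligible} if it belongs to every
ordering. As $-\sO$ is again an ordering, $k$ fails to be negligible exactly
when $k>0$ for some ordering.

\begin{remark}\label{rem:Q}
The quotient $M/(\sO\cap-\sO)$ is a totally ordered group, so its order extends
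to its tensor product with $\bQ$. Orderings also pull back under homomorphisms.
Hence $k$ is negligible in $M$ if and only if a positive multiple of $k$ is
negligible in $M\otimes\bQ$.
\end{remark}

\begin{example}
In $M=R$ only $0$ is negligible, since evaluation at any positive point with
$P=1$ gives an ordering. Now let $n=3$ and let $M$ be the free abelian group on
$k_1,k_2,k$, with
\[
 \rho_1k_1=\rho_2k_2=k,\qquad \rho_1k_2=\rho_2k_1=\rho_1k=\rho_2k=0 .
\]
If $k>0$, then $k_1>k_2$ and $k_2>k_1$. So $k$ is negligible, although it has
infinite order.
\end{example}

We next describe the chains to be compared. Let $a=(a_0,\dots,a_J)$ be further
variables, and let $\widehat R$ be obtained from $R[a]$ by inverting all
$\rho_i$ and $a_j$. Its units are the Laurent monomials, up to sign. A
\emph{scheme} consists of
\begin{itemize}
\item a finite set $\sS$ of \emph{species}, and a family $\sU$ of nonempty
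subsets of $\sS$, called \emph{carriers}, that covers $\sS$;
\item nonzero polynomials $g_s\in\bN[\rho,a]$, $s\in\sS$, homogeneous of degree
$2$ in $\rho$ and of degree $1$ in $a$;
\item a vector $\kappa\in\bZ^\sS$ with $\sum_s\kappa_sg_s=0$.
\end{itemize}
We put $g_u=\sum_{s\in u}g_s$ for $u\in\sU$, and require three conditions.
\begin{itemize}
\item[(S1)] In $\widehat R$, no two of the $g_s$ are associates, and no two of
the $g_u$ are associates.
\item[(S2)] The $g_u$ are linearly independent over $R$.
\item[(S3)] One species $s_0$ has $g_{s_0}=\rho_1^2(a_0+a_1)$ and lies in exactly
one carrier. No other $g_s$ involves $a_0$ or $a_1$.
\end{itemize}
The \emph{module of the scheme} is $M=\sN/\sum_{u\in\sU}\sN_u$, where
\[
 \sN=\Big\{k\in R^\sS:\ \sum_s k_sg_s=0\text{ in }R[a]\Big\},\qquad
 \sN_u=\sN\cap R^u .
\]
We regard $\kappa$ as an element of $M$. For a vector $k$ of integer polynomials,
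$k=k^+-k^-$ denotes its splitting according to the signs of the coefficients.

A scheme defines two graphs $G^-$ and $G^+$, whose edges have monomial weights.
Their \emph{main vertices} are a root $o$, the carriers and the species, said to
have \emph{stage} $0$, $1$ and $2$ respectively. Both graphs have
\begin{itemize}
\item $n$ loops at every main vertex, with weights $\rho_1,\dots,\rho_n$;
\item an edge $o\to u$ for each carrier $u$, and an edge $u\to s$ for each
$s\in u$, all of weight $1$;
\item an \emph{exit edge} $s\to o$ for each monomial of $g_s$, counted with
multiplicity, having that monomial as its weight.
\end{itemize}
In addition $G^\pm$ has $\kappa_s^\pm$ paths of length two from $o$ to $s$, each
with its own midpoint and with edges of weight $1$. This is the only difference
between the two graphs. The weight $\wt(\bp)$ of a path is the product of the
weights of its edges.

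An \emph{excursion} is a path from $o$ that ends with an exit edge and contains
no other. Its length is one more than the $\rho$-degree of its weight. Let
$\sE^\pm$ be the set of excursions of $G^\pm$, and put
\[
 A_1=\sum_ug_u,\qquad A_2=\sum_s\kappa_s^+g_s=\sum_s\kappa_s^-g_s,\qquad
 r_s=\frac{g_s}{\delta},\qquad r_u=\frac{g_u}{\delta^2}.
\]
As power series, $r_s$ and $r_u$ are the total weights of the paths from $s$ and
from $u$ up to the first exit edge inclusive. Both $\sE^-$ and $\sE^+$ have total
weight $(A_1+\delta A_2)/\delta^3$.

Let $\sV$ be the set of positive points $(\rho,a)$ with $\delta>0$ and
$\delta^3=A_1+\delta A_2$. Set $r_o=1$, and $r_v=r_s$ if $v$ is a midpoint
leading to $s$. In both graphs we then have
\begin{equation}\label{eq:harmonic}
 r_v=\sum_{e:\,v\to v'}\wt(e)\,r_{v'}\qquad\text{on }\sV .
\end{equation}
By (S3), the equation of $\sV$ can be written as $a_0+a_1=Q$, where $Q$ is a
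Laurent polynomial over $\bZ$ in the remaining variables. Give those variables
values that are reciprocals of distinct primes, with $P<1$ and with
$a_2,\dots,a_J$ so small that $Q>0$. Take two further primes $\ell\ne\ell'$ that
divide neither the numerator nor the denominator of $Q$, and put
$a_0=Q\ell/(\ell+\ell')$ and $a_1=Q\ell'/(\ell+\ell')$. The resulting \emph{base
point} of $\sV$ has rational, multiplicatively independent coordinates.

Finally, $X^\pm$ is the Markov chain on $G^\pm$ in which an edge $e:v\to v'$ has
probability $\wt(e)r_{v'}/r_v$, evaluated at the base point. Both chains are
mixing, have rational transition probabilities, and can be computed from the
scheme.

\subsection{\emph{Statement of Results}}

Our first result is a necessary condition, which applies to all powers of the
two chains.

\begin{thm}\label{thm:nec}
If $X^-\sim_m X^+$ for some $m\ge1$, then $\kappa$ is negligible in $M$.
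\end{thm}

Substitution of patches shows that there is no other obstruction.

\begin{thm}\label{thm:suf}
If $\kappa$ is negligible in $M$, then $X^-\sim X^+$.
\end{thm}

An ordering assigns signs to infinitely many elements, and the relations of a
module can force these signs to describe a tiling. This leads to the main
theorem.

\begin{thm}\label{thm:main}
From any finite nonempty set $\sT$ of Wang tiles one can compute two mixing
Markov chains $X^-$ and $X^+$, with rational transition probabilities, such that
the following hold.
\begin{enumerate}
\item There is a finitary isomorphism $X^-\to X^+$ whose coding lengths in both
directions have exponential tails.
\item If $\sT$ does not tile the plane, then $X^-\sim X^+$.
\item If $\sT$ tiles the plane, then $X^-\sim_m X^+$ fails for every $m\ge1$.
\end{enumerate}
\end{thm}

Berger \cite{Be} proved that no algorithm decides whether a finite set of Wang
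tiles can tile the plane. We obtain the answer to Problem~\ref{prob}.

\begin{corol}\label{cor:main}
Regular isomorphism of mixing Markov chains with rational transition
probabilities is undecidable. So is regular isomorphism of some power, and of
all sufficiently large powers, of two such chains.
\end{corol}

The theorem of Boyle and Tuncel quoted above gives a topological form of this.

\begin{corol}
It is undecidable whether two such chains have a common extension by right
closing block codes of degree one.
\end{corol}

By part (1) of Theorem~\ref{thm:main}, our two chains share every invariant of
isomorphism with finite expected coding times. These include the
$\beta$-function, the group $\Delta$ and the coset $c\Delta$ \cite{Kr,PS,Sc}.
The rank of $\Delta$ grows with $\sT$. We make no claim about chains of bounded
rank, or about topological conjugacy.

Theorem~\ref{thm:nec} is proved in Section~2, Theorem~\ref{thm:suf} in
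Section~3, and Theorem~\ref{thm:main} in Section~4.

\section{Necessary condition for $X^-\sim X^+$}

Throughout this section we assume that $X^-\sim_m X^+$.

\subsection{\emph{Graph-directed sets related to a regular isomorphism}}

Let $\Sigma^\pm$ be the space of one-sided infinite paths in $G^\pm$. A
\emph{cylinder} $[\bp]$ is the set of paths that begin with a finite path $\bp$
ending at a main vertex $v$. We call $v$ the \emph{vertex} of the cylinder. Every
compact open set is a finite disjoint union of cylinders. By
\eqref{eq:harmonic}, the rule $r([\bp])=\wt(\bp)r_v$ extends additively to
compact open sets $C$, and each $r(C)$ is a function on $\sV$. At the base point,
the law of the chain started at a given vertex is proportional to $r$.

The next lemma is close to a part of the main theorem of \cite{BT}. We give a
direct proof.

\begin{lemma}\label{lem:types}
There are a finite strongly connected directed graph with vertex set $\Omega$,
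nonempty compact open sets $E_\omega\subset\Sigma^-$ and
$F_\omega\subset\Sigma^+$ for $\omega\in\Omega$, and paths $\bp_e,\bq_e$ of
length $m$ for each arrow $e$, such that
\begin{equation}\label{eq:gds}
 E_\omega=\bigsqcup_{e:\,\omega\to\omega'}\bp_eE_{\omega'},\qquad
 F_\omega=\bigsqcup_{e:\,\omega\to\omega'}\bq_eF_{\omega'},
\end{equation}
and, at the base point,
\begin{equation}\label{eq:ratio}
 \frac{r(\bp_eE_{\omega'})}{r(E_\omega)}=\frac{r(\bq_eF_{\omega'})}{r(F_\omega)}.
\end{equation}
\end{lemma}

\begin{proof}
Write $y=\phi x$, and let $\sC$ be the $\sigma$-algebra generated by
$x_{(-\infty,0]}$ and $y_{(-\infty,0]}$. Given $x_{(-\infty,0]}$, the future
$x_{[1,\infty)}$ follows the Markov law, and by \eqref{eq:regular} the sequence
$y_{(-\infty,0]}$ is a function of $x_{[1,N]}$. So the law of $x_{[1,\infty)}$
given $\sC$ is the normalized restriction of $r$ to a set $E(x)$ defined by the
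first $N$ edges. In the same way the law of $y_{[1,\infty)}$ given $\sC$ defines
a set $F(x)$. The pair $(E(x),F(x))$ has finitely many values. Call those of
positive probability \emph{types}.

The $\sigma$-algebra $\sigma^{-m}\sC$ is generated by $\sC$ and the pair
$(x_{[1,m]},y_{[1,m]})$. Hence, for almost every $x$, each value $(\bp,\bq)$ of
this pair with conditional probability $\pi>0$ given $\sC$ determines a type
$\omega'$. Given that value as well, the laws of the two futures are the
normalized restrictions of $r$ to $\bp E_{\omega'}$ and $\bq F_{\omega'}$.

Given $\sC$, the pair $(\bp,\bq)$ is almost surely a function of either future.
So the laws belonging to different values are mutually singular, and their
average with weights $\pi$ is the law given $\sC$. Since $r$ is positive on
nonempty open sets, the sets $\bp E_{\omega'}$ partition $E(x)$, the sets
$\bq F_{\omega'}$ partition $F(x)$, and both sides of \eqref{eq:ratio} equal
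$\pi$. Choose one such $x$ for each type. This gives a finite graph on the types,
and we pass to a strongly connected component that no arrow leaves.
\end{proof}

\subsection{\emph{A measure-preserving property}}

Fix $\omega_0\in\Omega$ and write $E=E_{\omega_0}$, $F=F_{\omega_0}$. By
\eqref{eq:gds}, the infinite sequences of arrows from $\omega_0$ parametrize both
$E$ and $F$. This defines a homeomorphism $\psi:E\to F$. A sequence of $j$ arrows
ending at $\omega$ gives a \emph{piece} $\bp E_\omega$ of generation $j$, with
image $\bq F_\omega$.

\begin{lemma}\label{lem:linear}
There is a Laurent monomial $\eta$ such that $r(\psi C)=\eta\,r(C)$ on $\sV$ for
every compact open $C\subset E$. Moreover, for every cylinder $[\bp]\subset E$,
the set $\psi[\bp]$ is a disjoint union of a bounded number of cylinders $[\bq]$
for which $\wt(\bq)/\wt(\bp)$ lies in a fixed finite set.
\end{lemma}

\begin{proof}
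By \eqref{eq:ratio}, the product of $\wt(\bp_e)/\wt(\bq_e)$ around any closed
sequence of arrows is $1$ at the base point. By multiplicative independence it is
identically $1$. So there are Laurent monomials $\eta_\omega$, with
$\eta_{\omega_0}=1$, such that
$\eta_{\omega'}/\eta_\omega=\wt(\bp_e)/\wt(\bq_e)$ for each arrow
$e:\omega\to\omega'$.

Put $c_\omega=r(F_\omega)/(\eta_\omega r(E_\omega))$. By \eqref{eq:gds},
\[
 c_\omega=\sum_{e:\,\omega\to\omega'}
 \frac{r(\bp_eE_{\omega'})}{r(E_\omega)}\,c_{\omega'} .
\]
At each point of $\sV$ this is a convex combination with positive coefficients.
Taking $\omega$ with $c_\omega$ maximal, and using strong connectivity, we see
that $c_\omega=c$ does not depend on $\omega$. Hence $r(\psi C)=c\,r(C)$ for
pieces, and so for all compact open sets.

Let $\Lambda$ be the ring of functions on $\sV$ generated by the Laurent
monomials. The set $\sV$ is the graph of $a_0=Q-a_1$ over a nonempty open set. So
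$\Lambda$ is obtained from the Laurent polynomial ring over $\bZ$ in the other
variables by inverting the prime $Q-a_1$. It is a unique factorization domain
whose units are the Laurent monomials, up to sign.

Let $\sR=\sum_v\Lambda r_v$, a nonzero finitely generated submodule of the
fraction field of $\Lambda$. Both $E$ and $F$ contain cylinders with any
prescribed vertex. Hence $c\sR\subset\sR$ and $c^{-1}\sR\subset\sR$. Thus $c$ and
$c^{-1}$ are integral over $\Lambda$, so $c$ is a unit of $\Lambda$. Being
positive, it is a Laurent monomial $\eta$.

For the last assertion, let $j$ be minimal with $jm\ge|\bp|$. The cylinder
$[\bp]$ is a disjoint union of pieces $\bp\bp'E_\omega$ of generation $j$, with
$|\bp'|<m$. Different pieces have different pairs $(\bp',\omega)$, so their
number is bounded. The image of such a piece is $\bq F_\omega$, where
$\wt(\bq)=\wt(\bp\bp')/\eta_\omega$. Now split each $F_\omega$ into cylinders in a
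fixed way.
\end{proof}

Define the \emph{position} of a cylinder $[\bp]\subset E$ to be $\wt(\bp)$, and
that of $[\bq]\subset F$ to be $\wt(\bq)/\eta$. From now on we divide $r$ by
$\eta$ on $F$. Then $\psi$ preserves $r$, and on either side a cylinder with
position $\gamma$ and vertex $v$ has $r=\gamma r_v$. Its \emph{level} is
$3\deg_a\gamma$ plus the stage of $v$. Following a loop keeps the level, and every
other move between main vertices increases it.

Fix a positive point $(\bar\rho,\bar a)$ with $P(\bar\rho)=1$. For $0<\delta<1$
consider the point of $\sV$ given by
\begin{equation}\label{eq:curve}
 \rho=(1-\delta)\bar\rho,\qquad
 a=\frac{\delta^3}{(A_1+\delta A_2)(\rho,\bar a)}\,\bar a .
\end{equation}
Put $g_o=1$. As $\delta\to0$, a cylinder with position $\gamma$, vertex $v$ and
level $\lambda$ satisfies
\begin{equation}\label{eq:asym}
 \gamma r_v=(1+o(1))\,\delta^\lambda\,
 \big(A_1^{-\lceil\lambda/3\rceil}\gamma g_v\big)(\bar\rho,\bar a).
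\end{equation}
An element of $\widehat R$ that vanishes at all such points $(\bar\rho,\bar a)$
is zero.

\begin{lemma}\label{lem:level}
Let $C\subset E$ be a cylinder with position $\gamma$, vertex $v$ and level
$\lambda$, and partition $\psi C$ into cylinders. All of them have level at least
$\lambda$. Those of level $\lambda$ have vertex $v$, and their positions add up to
$\gamma$ in $\widehat R$. The same holds for $\psi^{-1}$ and cylinders in $F$.
\end{lemma}

\begin{proof}
Write $\gamma_D$ and $v_D$ for the position and vertex of a cylinder $D$. The
leading terms in \eqref{eq:asym} are positive, so they cannot cancel. Hence the
least level in the partition is $\lambda$, and
\begin{equation}\label{eq:lead}
 \gamma g_v=\sum_{D\text{ of level }\lambda}\gamma_D\,g_{v_D}
 \qquad\text{in }\widehat R .
\end{equation}
Let $D$ occur in this sum. The cylinders of level $\lambda$ in
$\psi^{-1}D\subset C$ arise from $C$ by following loops, so they have vertex $v$.
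The analogue of \eqref{eq:lead} for $D$ shows that $g_v$ divides $g_{v_D}$.
Applying \eqref{eq:lead} to one of these cylinders, whose image lies in $D$, shows
that $g_{v_D}$ divides $g_v$. The two vertices have the same stage, so $v_D=v$ by
(S1). Cancel $g_v$ in \eqref{eq:lead}. The argument for $\psi^{-1}$ is the same.
\end{proof}

\subsection{\emph{The maximum principle and the proof of Theorem~\ref{thm:nec}}}

Let $\sH$ be the $\bZ[\rho]$-module generated by the main vertices, with the
relations
\begin{equation}\label{eq:H}
 \delta o=\sum_{u\in\sU}u+\sum_{s}\kappa^+_ss,\qquad
 \delta u=\sum_{s\in u}s,\qquad \delta s=0 .
\end{equation}
These relations are triangular, with the nonzero divisor $\delta$ on the diagonal.
So the species generate a copy of $R^\sS$ in $\sH$.

Let $C\subset E$ be a cylinder with position $\gamma$ and vertex $v$. Partition
$\psi C$ into cylinders $D$. By Lemma~\ref{lem:level}, all of them satisfy
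$\deg_a\gamma_D\ge\deg_a\gamma$. Suppose that equality holds for $D$. By the same
lemma, $\gamma_D$ equals in $\widehat R$ a sum of positions of cylinders in $C$
with vertex $v_D$ and the level of $D$. These arise from $C$ without using an exit
edge. Therefore $v_D$ can be reached from $v$ without an exit edge, and
$\gamma_D/\gamma\in R$. By unique factorization, $\gamma_D/\gamma$ is a monomial in
$\rho$ with nonnegative exponents. We may thus define
\[
 \langle C\rangle=\sum_{\deg_a\gamma_D=\deg_a\gamma}
 \frac{\gamma_D}{\gamma}\,v_D\in\sH .
\]
By \eqref{eq:H}, this does not depend on the partition.

\begin{lemma}\label{lem:class}
We have $\langle C\rangle=v+k(C)$, where $k(C)\in\sN$ if $v=o$, $k(C)\in\sN_v$ if
$v$ is a carrier, and $k(C)=0$ if $v$ is a species. Only finitely many values
$k(C)$ occur.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:level}, the coefficient of $v$ in the sum defining
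$\langle C\rangle$ is $1$ modulo $\delta$. Using the relation for $\delta v$, we get
$\langle C\rangle=v+k$, where $k$ is a combination of vertices of later stage that
are reachable from $v$ without an exit edge. This settles the case of a species.

Now evaluate along \eqref{eq:curve}, replacing each vertex $v'$ by $r_{v'}$. The
relations \eqref{eq:H} hold up to $O(\delta^3)$. Each cylinder omitted from
$\langle C\rangle$ contributes $O(\delta^3)$ to $r(\psi C)/\gamma$. Since
$r(\psi C)/\gamma=r_v$, we obtain
\[
 \sum_uk_ur_u+\sum_sk_sr_s=O(\delta^3).
\]
By \eqref{eq:asym}, the terms of order $\delta$ give $\sum_uk_ug_u=0$ in $R[a]$. By
(S2), every $k_u$ is divisible by $\delta$, so \eqref{eq:H} allows us to assume
that all $k_u$ are zero. The terms of order $\delta^2$ then give
$\sum_sk_sg_s=0$ in $R[a]$, that is, $k\in\sN$. If $v$ is a carrier, then $k$
involves only species in $v$. Finiteness follows from Lemma~\ref{lem:linear}.
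\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nec}]
Let $C\subset E$ be a cylinder with vertex $o$. It is the disjoint union of the
cylinders $C_1,\dots,C_n$ obtained by following a loop, one cylinder $C_u$ for each
carrier, and $\kappa_s^-$ cylinders with vertex $s$ for each species. By
Lemma~\ref{lem:class},
\[
 o+k(C)=\sum_i\rho_i\big(o+k(C_i)\big)+\sum_u\big(u+k(C_u)\big)
 +\sum_s\kappa_s^-s .
\]
Using the first relation in \eqref{eq:H} and $k(C_u)\in\sN_u$, we get
\[
 k(C)+\kappa=\sum_i\rho_i\,k(C_i)\qquad\text{in }M.
\]
Take any ordering of $M$. Among the cylinders with vertex $o$, choose $C$ so that
$k(C)$ is maximal. This is possible because there are finitely many values. Then
\[
 k(C)+\kappa\le\sum_i\rho_i\,k(C)=k(C).
\]
So $\kappa\le0$ in every ordering, and $\kappa$ is negligible.
\end{proof}

\section{Sufficient condition for $X^-\sim X^+$}

Throughout this section $\kappa$ is negligible in $M$.

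\subsection{\emph{The family $\sF_L$}}

By a \emph{$d$-vector} we mean a vector in $\bZ[\rho]^\sS$ whose entries are
homogeneous of degree $d$ and whose image in $R^\sS$ lies in $\sN$. By homogeneity,
a $d$-vector $k$ satisfies $\sum_sk_sg_s=0$ as a polynomial identity.

\begin{lemma}\label{lem:family}
There are positive integers $d$ and $B$ with the following property. For every
$L\ge d$ there is a finite set $\sF_L$ of $d$-vectors, containing $0$, such that
each $k\in\sF_L$ satisfies
\begin{equation}\label{eq:balance}
 P^Lk+LP^{L+d}\kappa=\sum_{|\bi|=L}\rho_\bi\Big(k_\bi+\sum_{u\in\sU}h_u\Big)
\end{equation}
for some $k_\bi\in\sF_L$ and some $d$-vectors $h_u$ supported on $u$. All
coefficients of $k$, $k_\bi$ and $h_u$ are at most $BL$ in absolute value.
\end{lemma}

\begin{proof}
For $\eps\in\{\pm1\}^\sN$, the finite sums $-\sum_{b\in\sN}\eps_b\xi_bb$ with
$\xi_b\in\bN[\rho]$ project onto an ordering of $M$. This ordering contains
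$\kappa$, and the identity expressing this involves only finitely many coordinates
of $\eps$. By compactness of $\{\pm1\}^\sN$, there is a finite set $\sB\subset\sN$
such that for every $\eps\in\{\pm1\}^\sB$ we have, in $R^\sS$,
\begin{equation}\label{eq:cert}
 \kappa=-\sum_{b\in\sB}\eps_b\xi_{\eps,b}\,b+\sum_uh_{\eps,u},\qquad
 \xi_{\eps,b}\in\bN[\rho],\quad h_{\eps,u}\in\sN_u .
\end{equation}
Multiplying monomials by powers of $P$, we may take all $b$, $\xi_{\eps,b}$ and
$h_{\eps,u}$ homogeneous of one degree $d\ge1$. Write
$\xi_{\eps,b}=\sum_{|\bi|=d}n_{\eps,b}(\bi)\rho_\bi$ with integers
$0\le n_{\eps,b}(\bi)\le B_0$. For a longer word $\bi$, let $n_{\eps,b}(\bi)$ be the
value at its prefix of length $d$. Define
\[
 \sF_L=\Big\{\sum_{b\in\sB}m_bb:\ m_b\in\bZ,\ |m_b|\le B_0L\Big\}.
\]
Given $k=\sum_bm_bb$ in $\sF_L$, choose $\eps$ with $\eps_bm_b\ge0$ for all $b$, and
put
\[
 k_\bi=\sum_b\big(m_b-L\eps_bn_{\eps,b}(\bi)\big)b,\qquad h_u=Lh_{\eps,u}.
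\]
Each $m_b$ is changed by at most $B_0L$, in the direction opposite to its sign. So
$k_\bi\in\sF_L$. By \eqref{eq:cert}, the two sides of \eqref{eq:balance} agree modulo
$\delta$. Both are homogeneous of degree $L+d$, so they are equal. The bound on the
coefficients is clear.
\end{proof}

Fix $L\ge d$ with
\begin{equation}\label{eq:L}
 L(L+1)/2\ \ge\ BL\,(|\sU|+2),
\end{equation}
and fix one decomposition \eqref{eq:balance} for each $k\in\sF_L$.

\subsection{\emph{Substitution of patches}}

Let $\bp$ be a path in $G^\pm$ from $o$ to a main vertex $v$, with no exit edge. The
set of excursions that begin with $\bp$ is called a \emph{$v$-patch}. Its
\emph{position} is $\wt(\bp)$, and its \emph{depth} is the number of loops in $\bp$.
The length of $\bp$ is the depth plus the stage of $v$. To \emph{expand} a patch to a
larger depth $j$ is to cut each of its excursions after the $j$th loop. This
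partitions the patch into patches of depth $j$ and finitely many single excursions
with fewer than $j$ loops.

We use three kinds of pairs $(E,F)$ with $E\subset\sE^-$ and $F\subset\sE^+$.
\begin{itemize}
\item A \emph{single pair} consists of two excursions of equal weight.
\item A \emph{substitution} consists of two $v$-patches at the same position, with
$v\ne o$. Replacing one defining path by the other is a weight-preserving bijection
between them.
\item A \emph{block} of type $(v,k)$ at position $\gamma$, where $k$ is a $d$-vector,
is defined as follows. Each of $E$ and $F$ is a disjoint union of a $v$-patch at
position $\gamma$, its \emph{core}, and finitely many further patches, its
\emph{load}. The load of $E$ has one $s$-patch for each monomial of $\gamma k_s^-$,
counted with multiplicity, at that position. The load of $F$ is described by
$\gamma k^+$ in the same way.
\end{itemize}
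We allow only finitely many types: $(o,k)$ for $k\in\sF_L$, and $(u,h_u)$ for the
vectors $h_u$ fixed above. In every pair of the three kinds, $E$ and $F$ have the same
total weight as power series. For blocks this follows from $\sum_sk_sg_s=0$.

\begin{lemma}\label{lem:subst}
Every block of depth $j$ can be partitioned into finitely many single pairs,
substitutions and blocks. Each new block has depth $j+L$ or $j+BL$, and its two sides
lie in the two cores of the old block. The partition is made of patches of depth at
most $j+BL+d$ and single excursions with fewer than $j+BL+d$ loops.
\end{lemma}

\begin{proof}
We measure positions and depths relative to those of the block. Inequalities between
polynomials are meant coefficient by coefficient.

\smallskip
\noindent\textbf{Case 1.} The type is $(o,k)$. Expand both cores to depth $L$. For each
word $\bi$ of length $L$, this produces at position $\rho_\bi$ one $o$-patch, $L$
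patches for each carrier, and
\[
 \theta_s^\pm=\nu_sL(L+1)/2+L\kappa_s^\pm
\]
patches for each species $s$. Here $\nu_s\ge1$ is the number of carriers containing
$s$, and the sign is $-$ for $E$ and $+$ for $F$. Expand all these species patches,
and both loads, to depth $L+d$. The species patches in the cores are now described by
$P^{L+d}\theta^\pm$, and the old loads by $P^Lk^\pm$.

For each $\bi$, the two $o$-patches become the cores of a block of type $(o,k_\bi)$.
For each $\bi$ and $u$, one pair of $u$-patches becomes the cores of a block of type
$(u,h_u)$, and the other $L-1$ pairs become substitutions. The new blocks need loads
described by
\[
 W^\pm=\sum_{|\bi|=L}\rho_\bi\Big(k_\bi^\pm+\sum_uh_u^\pm\Big).
\]
We take these from the species patches in the old cores. We also pair each patch of the
old load of $E$ with a patch of the same species and position in the old core of $F$,
and conversely. Thus the old mismatch is traded for one made of fresh patches. What
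remains in the two cores is described by
\[
 P^{L+d}\theta^--W^--P^Lk^+\qquad\text{and}\qquad P^{L+d}\theta^+-W^+-P^Lk^- .
\]
A homogeneous polynomial of degree $d$ with coefficients at most $BL$ is at most
$BL\,P^d$. So both vectors are nonnegative by \eqref{eq:L}, which shows that there were
enough patches for the choices above. The two vectors are equal by \eqref{eq:balance}.
Hence the remaining species patches can be grouped into substitutions.

\smallskip
\noindent\textbf{Case 2.} The type is $(u,h)$, with $h$ supported on $u$. Put $L'=BL$
and expand both cores to depth $L'$. For each word of length $L'$ this produces one
$u$-patch, and $L'$ patches for each $s\in u$. Expand the species patches and the loads
to depth $L'+d$. Make each pair of $u$-patches the cores of a block of type $(u,h)$, and
proceed as in Case~1. For $s\in u$, what remains on either side is
\[
 L'P^{L'+d}-P^{L'}(h_s^++h_s^-)\ \ge\ 0 .
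\]
These patches are again grouped into substitutions.

\smallskip
In both cases only finitely many single excursions are left. The old block and all the
new pairs have sides of equal total weight. So the leftover excursions have the same
total weight on both sides, and can be grouped into single pairs.
\end{proof}

\subsection{\emph{The common decomposition and the proof of Theorem~\ref{thm:suf}}}

We first record how a matching of excursions yields an isomorphism.

\begin{lemma}\label{lem:iso}
Every weight-preserving bijection $\Psi:\sE^-\to\sE^+$ induces a finitary isomorphism
$\phi:X^-\to X^+$ whose coding lengths in both directions have exponential tails.
\end{lemma}

\begin{proof}
Cutting after each exit edge splits almost every point of $X^\pm$ into excursions. They
are independent, and each has probability equal to its weight at the base point. Since
the weight determines the length, we can define $\phi$ by replacing each excursion with
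its image in the same place. The two stationary measures are the stationary renewal
processes built from the two laws on excursions. As $\Psi$ identifies these laws and
preserves lengths, $\phi$ is an isomorphism. In both directions, the symbol at time $0$
is determined by the excursion covering time $0$ and the exit edge before it. The length
of that excursion has an exponential tail, because the chains are finite and irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:suf}]
The pair $(\sE^-,\sE^+)$ is a block of type $(o,0)$ and depth $0$. Apply
Lemma~\ref{lem:subst} to it, then to all the new blocks, and so on. A block of depth $j$
contains only excursions with at least $j$ loops. So every excursion eventually falls
into a single pair or a substitution, and we obtain a weight-preserving bijection
$\Psi:\sE^-\to\sE^+$.

Put $N=2BL+d+2$. We claim that if two different excursions have a longest common prefix
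of length $\ell$, then their images have a common prefix of length at least $\ell-N$.
Consider the last block that contains both excursions, and let $j$ be its depth. If they
lie in the same substitution of its partition, then their images agree for exactly
$\ell$ edges. Otherwise they lie in different members of a partition into patches and
single excursions, all defined by paths of length at most $j+BL+d+2$. Hence
$\ell\le j+BL+d+2$. On the other hand, both images lie in the core of the preceding block,
if there is one, so they agree for at least $j-BL$ edges. This proves the claim. The same
argument applies to $\Psi^{-1}$.

Let $\phi$ be given by Lemma~\ref{lem:iso}. The sequence $x_{(-\infty,N]}$ determines all
excursions that end by time $N$, and hence their images. If the excursion covering time
$0$ ends later, then by the claim all its possible completions have images that agree up
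to time $0$. So $x_{(-\infty,N]}$ determines $(\phi x)_{(-\infty,0]}$. The same holds for
$\phi^{-1}$, and \eqref{eq:regular} follows.
\end{proof}

\section{Undecidability of $X^-\sim X^+$}

\subsection{\emph{The module of a tile set}}

Let $\sT$ be a finite nonempty set of Wang tiles, and let $e_1,e_2$ be the standard basis
of $\bZ^2$. A \emph{literal} is a triple
$(\eps,\alpha,w)\in\{\pm1\}\times\sT\times\{0,e_1,e_2\}$. The \emph{clauses} of $\sT$ are
the set $\{(+1,\alpha,0):\alpha\in\sT\}$, and the sets $\{(-1,\alpha,0),(-1,\alpha',e_i)\}$
for which $\alpha'$ may not be placed next to $\alpha$ in direction $e_i$.

A function $\tau:\sT\times\bN^2\to\{\pm1\}$ is a \emph{solution} if, for every $z\in\bN^2$,
every clause contains a literal $(\eps,\alpha,w)$ with $\tau(\alpha,z+w)=\eps$. A tiling of
$\bN^2$ gives a solution. Conversely, a solution gives a tiling of $\bN^2$ if we choose at
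each site $z$ a tile $\alpha$ with $\tau(\alpha,z)=+1$. By compactness, a solution exists if
and only if $\sT$ tiles the plane.

We name the variables $\rho_i$ as follows: $x_0,x_1,x_2,p,p_1,p_2,q$, and one variable
$y_{c,\ell}$ for each clause $c$ and each literal $\ell\in c$. Put
\[
 t_1=3x_1-1,\qquad t_2=3x_2-1,\qquad t^z=t_1^{z_1}t_2^{z_2}.
\]
Let $M_\sT$ be the $R$-module with generators $\Theta$, $K$, $Z$ and $Y_\alpha$ for
$\alpha\in\sT$, subject to the relations
\begin{gather}
 qZ=p_1K=p_2K=\Theta,\qquad qK=pK=0,\label{eq:r1}\\
 p\,t_iZ=p_iZ\qquad(i=1,2),\label{eq:r2}\\
 pZ=\sum_{\ell=(\eps,\alpha,w)\in c}\eps\,y_{c,\ell}\,t^wY_\alpha
 \qquad\text{for each clause }c.\label{eq:r3}
\end{gather}
The relations \eqref{eq:r3} express the clauses. The others prevent an ordering from
ignoring the sites far from the origin.

\begin{lemma}\label{lem:tiles}
The element $\Theta$ is negligible in $M_\sT$ if and only if $\sT$ does not tile the plane.
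\end{lemma}

\begin{proof}
Suppose that $\Theta>0$ in some ordering. From $qZ>qK$ we get $Z>K$. If $t^zZ>K$, then
\[
 p\,t^{z+e_i}Z=p_i\,t^zZ\ \ge\ p_iK=\Theta\ >\ 0=pK,
\]
and hence $t^{z+e_i}Z>K$. By induction, $p\,t^zZ>0$ for every $z\in\bN^2\setminus\{0\}$.
Define $\tau(\alpha,z)=+1$ if $t^{z+e_1}Y_\alpha>0$, and $\tau(\alpha,z)=-1$ otherwise.
Multiply \eqref{eq:r3} by $t^{z+e_1}$. The left side is then $>0$, so some term on the right
is $>0$. For the corresponding literal, $\eps\,t^{z+e_1+w}Y_\alpha>0$, and so
$\tau(\alpha,z+w)=\eps$. Thus $\tau$ is a solution.

Conversely, let $\tau$ be a solution. We construct a totally ordered $\bQ$-vector space $V$
with an $R$-module structure, in which the relations hold and $\Theta>0$. Pulling its order
back to $M_\sT$ will complete the proof.

\smallskip
\noindent\textbf{Step 1.} Let $V_0$ be the free $\bQ[t_1,t_2]$-module on $Z$ and the
$Y_\alpha$. Its part of degree $z$ has the basis $t^zZ$, $\tau(\alpha,z)t^zY_\alpha$
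($\alpha\in\sT$). Order this part lexicographically with respect to that basis, with $t^zZ$
first.

\smallskip
\noindent\textbf{Step 2.} Let $\mathcal Y$ consist of $p,p_1,p_2$ and all the $y_{c,\ell}$.
Assign degree $0$ to $p$, degree $e_i$ to $p_i$, and degree $-w$ to $y_{c,\ell}$ when
$\ell=(\eps,\alpha,w)$. Take a formal copy $yV_0$ of $V_0$ for each $y\in\mathcal Y$. Let
$V_1$ be the quotient of $\bigoplus_yyV_0$ by the $\bQ[t_1,t_2]$-submodule generated by the
relations \eqref{eq:r2} and \eqref{eq:r3}. These are homogeneous, so $V_1$ is graded by
$\bZ^2$.

In degree $z$, the space of relations is spanned by finitely many elements of the form
\[
 \Xi_j=p\,t^zZ-\sum_{y\in\mathcal Y_j}y\,v_y,\qquad v_y\in V_0,
\]
where the sets $\mathcal Y_j\subset\mathcal Y\setminus\{p\}$ are disjoint. In each $\Xi_j$ at
least one $v_y$ is strictly positive. For \eqref{eq:r2} this holds because
$t^{z-e_i}Z>0$, and for \eqref{eq:r3} because $\tau$ is a solution.

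Suppose that $\sum_j\lambda_j\Xi_j=\sum_yy\,v'_y$ with all $v'_y\ge0$. Looking at a component
$y\in\mathcal Y_j$ with $v_y>0$ gives $\lambda_j\le0$ for each $j$. Looking at the component
$p$ gives $\sum_j\lambda_j\ge0$. So all $\lambda_j$ and all $v'_y$ vanish. Consequently the
elements $\sum_yy\,v'_y$ of degree $z$, with $v'_y\ge0$ not all zero, form a convex cone in
$V_1$ that does not contain $0$. Choose a total order on the degree $z$ part of $V_1$ in which
this cone is positive.

\smallskip
\noindent\textbf{Step 3.} Order $\bZ^2$ lexicographically. Give an element of $V_0$ or $V_1$
the sign of its nonzero homogeneous component of least degree. Each $y\in\mathcal Y$ then
defines a strictly increasing map $V_0\to V_1$. Order
\[
 V=V_0\oplus\bQ K\oplus V_1\oplus\bQ\Theta
\]
lexicographically, with the summands in the order written.

Let $t_1$ and $t_2$ annihilate $K$ and $\Theta$. Let each $y\in\mathcal Y$ act on $V_0$ as above
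and annihilate $V_1\oplus\bQ\Theta$. Put $p_1K=p_2K=\Theta$, and $yK=0$ for the other
$y\in\mathcal Y$. Let $q$ send an element of $V$ to $\Theta$ times its coefficient of $t^0Z$,
which is the very first coordinate. All operators in $\mathcal Y\cup\{q\}$ are nondecreasing
and commute with $t_1$ and $t_2$. The product of any two of them is zero, so they commute with
each other. Finally put
\[
 x_1=\frac{1+t_1}{3},\qquad x_2=\frac{1+t_2}{3},\qquad
 x_0=\frac{1-t_1-t_2}{3}-q-\sum_{y\in\mathcal Y}y .
\]
The variables now add up to $1$, so $V$ is an $R$-module. Each of the operators $t_i$, $q$ and
$y$ sends every graded part or summand of $V$ into later ones. Hence $x_0$, $x_1$ and $x_2$
multiply the leading component of a vector by $1/3$, and so preserve signs. The relations
\eqref{eq:r1}--\eqref{eq:r3} hold by construction, and $\Theta>0$.
\end{proof}

\subsection{\emph{Realization by a scheme and the proof of Theorem~\ref{thm:main}}}

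\begin{lemma}\label{lem:real}
Let $M'$ be the $R$-module with finitely many generators $f_j$ and finitely many relations
$\sum_jm_{lj}f_j=0$. Assume that there is at least one relation, and that the
$m_{lj}\in\bZ[\rho]$ have degree at most $2$. Then one can compute a scheme for which there is an
isomorphism $M\otimes\bQ\to M'\otimes\bQ$ taking $\kappa$ to a positive multiple of $f_1$.
\end{lemma}

\begin{proof}
Using $P$, make every $m_{lj}$ homogeneous of degree $2$. Besides $a_0$ and $a_1$, the variables
$a$ are named $b_j$, $c_l$, $c'_l$ and $c''_l$. The species, each with an auxiliary polynomial
$g^0$, are as follows.
\[
\begin{array}{c|ccccc}
 \text{species}& s_0 & s_j,\ s'_j & \pi_l^\pm & \theta_l & \theta'_l\\[2pt] \hline
 \rule{0pt}{12pt}g^0 & \rho_1^2(a_0+a_1) & P^2b_j & P^2c_l+\sum_jm_{lj}^\pm b_j
 & P^2c'_l & P^2c''_l
\end{array}
\]
Number the species by distinct positive integers $\iota(s)$, with $\iota(s_0)=1$, and put
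$g_s=\iota(s)g_s^0$. The carriers are $\{s_0\}$ and, for each $l$,
\[
 u_l=\{s_j\}_j\cup\{\pi_l^+,\pi_l^-,\theta_l\},\qquad
 u'_l=\{s'_j\}_j\cup\{\pi_l^+,\pi_l^-,\theta'_l\}.
\]
Put $\kappa=\iota(s'_1)s_1-\iota(s_1)s'_1$, so that $\sum_s\kappa_sg_s=0$.

Condition (S3) is clear. Each $g_u$ involves a variable that occurs in no other $g_{u'}$, which
gives (S2). Each $g_u$ also involves at least two of the variables $a$. A Laurent monomial that
turns such a linear form into another linear form cannot involve $a$, so associate forms involve
the same variables. Hence no two $g_u$ are associates. Each $g^0_s$, as a linear form in $a$, has
a coefficient that is a unit of $\widehat R$. So if $g_s$ and $g_{s'}$ are associates, then
$\iota(s)/\iota(s')$ is a unit of $\widehat R$, and $s=s'$. This proves (S1).

Write $\bar s=s/\iota(s)$. Comparing coefficients of the variables $a$ shows that $\sN\otimes\bQ$
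is free over $R\otimes\bQ$ on the elements
\[
 \hat f_j=\bar s_j-\bar s'_j,\qquad
 \hat h_l=\bar\pi_l^+-\bar\pi_l^--\sum_jm_{lj}\bar s_j .
\]
The submodule $\sN_{u_l}\otimes\bQ$ is generated by $\hat h_l$, the submodule
$\sN_{u'_l}\otimes\bQ$ is generated by $\hat h_l+\sum_jm_{lj}\hat f_j$, and $\sN_{\{s_0\}}=0$.
Therefore $\hat f_j\mapsto f_j$, $\hat h_l\mapsto0$ induces the required isomorphism. It takes
$\kappa$ to $\iota(s_1)\iota(s'_1)f_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The relations of $M_\sT$ have degree at most $2$. Apply Lemma~\ref{lem:real} to $M_\sT$ with
$f_1=\Theta$, and let $X^-$ and $X^+$ be the chains of the resulting scheme. The sets $\sE^-$ and
$\sE^+$ have the same total weight as power series, so there is a weight-preserving bijection
between them. Lemma~\ref{lem:iso} then gives (1). By Remark~\ref{rem:Q} and
Lemma~\ref{lem:tiles}, $\kappa$ is negligible if and only if $\sT$ does not tile the plane. So (2)
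follows from Theorem~\ref{thm:suf}, and (3) from Theorem~\ref{thm:nec}.
\end{proof}

\end{document}
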